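# Precise inversion of adjunction for klt centres, in every dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kollár–Shokurov conjecture on precise inversion of adjunction for purely log terminal pairs of arbitrary dimension. By examples of Nakamura and Shibata, the conjecture fails without a hypothesis of this kind. We also prove a version for log canonical centres of arbitrary codimension, and deduce that minimal log discrepancies are lower semicontinuous in families of klt singularities.

## 1. Introduction

We work over $\mathbb C$. A *pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb R$-divisor such that $K_X+\Delta$ is $\mathbb R$-Cartier. We write $a(E;X,\Delta)$ for the log discrepancy of a prime divisor $E$ over $X$. The minimal log discrepancy $\operatorname{mld}_\eta(X,\Delta)$ is the infimum of these numbers over the divisors with centre $\overline{\{\eta\}}$.

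The conjecture on precise inversion of adjunction [K+, 17.3] predicts that
$$\operatorname{mld}_\eta(X,S+B)=\operatorname{mld}_\eta(S,\operatorname{Diff}_SB)\tag{1}$$
for a normal prime divisor $S$. Ambro [Am] proposed a version for minimal lc centres. The inequality $\le$ is elementary. The following was known about the converse.

- The qualitative statements hold: plt corresponds to klt [K+, 17.6], and lc to lc [Ka1].
- Equality holds when $X$ is of klt type and the left side is at most one ([BCHM, 1.4.5], [Ka3, 7.5]).
- For $S$ Cartier, it holds when $X$ is smooth [EMY] or a local complete intersection [EM1]. It also holds when $X$ is a finite quotient of a local complete intersection and $S$ is klt [NS1, NS3].
- For $S$ Cartier, it holds when $\dim X\le4$ [NS3]. It fails in every dimension $\ge5$, in examples where $S$ is not klt [NS2].
- In higher codimension and for $X$ smooth, Takagi [Ta] proved an inversion of adjunction for $\mathbb Q$-Gorenstein subvarieties. It was made precise in [Ka2, EM2].

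We prove the klt case with no restriction on the dimension or on the equations of $X$.

**Theorem A.** *Let $(X,S+B)$ be an lc pair, where $S$ is a prime divisor. Assume that $(X,S+B_0)$ is plt for some $B_0\ge0$. Then (1) holds at every non-generic point $\eta\in S$.*

The hypothesis holds near $S$ if $S$ is normal and $(S,\operatorname{Diff}_SB)$ is klt. It also holds near $S$ if $X$ is $\mathbb Q$-Gorenstein and $S$ is a klt Cartier divisor. In general $S$ need not be $\mathbb Q$-Cartier.

Call a normal subvariety $W\subset X$ of codimension $c\geq 1$ a *stratum* of $(X,\Delta)$ if, at its generic point, $X$ is smooth and $\Delta$ is a sum of $c$ smooth divisors crossing transversally along $W$. The Poincaré residue defines a different $\Delta_W$ with $K_W+\Delta_W=(K_X+\Delta)|_W$ [Ko3, 4.18].

**Theorem B.** *Let $W$ be a stratum of an lc pair $(X,\Delta)$. Assume:*

$(*)$ *locally along $W$ there is an lc pair $(X,\Delta')$ with rational coefficients whose only lc centre is $W$.*

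*Let $E$ be a prime divisor over $X$ with centre $Z$, and let $Z'\ne W$ be an irreducible component of $Z\cap W$. Then some prime divisor $E'$ over $W$ with centre $Z'$ satisfies*
$$a(E';W,\Delta_W)\le a(E;X,\Delta).$$
*Consequently $\operatorname{mld}_\eta(X,\Delta)=\operatorname{mld}_\eta(W,\Delta_W)$ at every non-generic point $\eta\in W$.*

By the usual tie-breaking, $(*)$ holds whenever $X$ is of klt type and $W$ is a minimal lc centre of $(X,\Delta)$.

**Corollary C.** *Let $(X,B)$ be a pair and $X\to T$ a flat morphism of positive relative dimension to a smooth curve, with a section $\sigma$. Suppose that the fibre $X_0$ is normal and not in $\operatorname{Supp}B$, and that $(X_0,B_0)$ is klt, where $B_0$ is the different. Then for all $t$ near $0$,*
$$\operatorname{mld}_{\sigma(0)}(X_0,B_0)\le\operatorname{mld}_{\sigma(t)}(X_t,B_t).$$

Landi [La] recently proved lower semicontinuity on a fixed variety. His theorem for families assumes that the family is a product, and he leaves the general klt case open [La, Remark 1.3]. Corollary C fails for lc fibres [NS2].

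**Method.** As in [EMY], the last step is a count of equations. We do it in Drinfeld's finite-dimensional models of spaces of discs [Dr], where no complete intersection hypothesis is needed. The difficulty is to degenerate a disc transverse to $E$ into a sufficiently general arc of $W$, without letting the moving disc meet the singular locus anywhere else. Two results make this possible.

1. A klt singularity has an orbifold resolution all of whose untwisted arcs can be deformed off the singular locus (Theorem 4.1).
2. Every twisted sector of that resolution can be moved into $W$ (Theorem 6.1).

The second is an orbifold analogue of the Hacon–McKernan theorem [HM], and we use their ordering of the components of a fibre. Rational chain connectedness was used to produce twisted arcs on quotient singularities in [NS1].

Besides standard results, we use one recent theorem. See [JLR] for earlier work and [CT] for related results.

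**Theorem X** (Z. Xu [Xu, Theorem 1.1]). *The smooth locus of a positive-dimensional klt Fano variety contains a free rational curve, that is, a nonconstant map from $\mathbb P^1$ along which the tangent bundle is globally generated.*

## 2. Preliminaries

Varieties are quasi-projective and resolutions are projective. The letter $K$ denotes an algebraically closed field containing $\mathbb C$. An open set is *big* if its complement has codimension at least two.

An *orbifold* is a smooth connected separated Deligne–Mumford stack with trivial generic stabilizer and quasi-projective coarse space. A *standard boundary* on a normal variety $V$ is a divisor $D=\sum(1-1/m_i)D_i$ with positive integers $m_i$.

An *orbifold model* of $(V,D)$ is an orbifold, proper and birational over $V$, that agrees over a big open set with the root stack of order $m_i$ along $D_i$. There is no condition on stabilizers along exceptional divisors. We use two facts.

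**(O1)** Every orbifold is $[U/\mathrm{GL}_r]$ with $U$ smooth and quasi-affine [To, Theorems 1.1, 1.2].

**(O2)** The valuative criterion for a proper morphism of Deligne–Mumford stacks holds after passing to a root stack of the discrete valuation ring [BV]. By purity [AV, 2.4.1], every orbifold model of $(V,D)$ is therefore dominated by one that is a root stack over a log resolution. The resolution can be taken as high as we like.

**Lemma 2.1.** *Let $(V,D)$ be a projective klt pair of positive dimension, with $D$ standard and $-(K_V+D)$ ample. Over any big open subset of $V$, every orbifold model of $(V,D)$ contains a free rational curve.*

*Proof.* Shrink the big open set $V^\circ$ so that the model is the root stack there. The cone
$$C=\operatorname{Spec}\bigoplus_{k\ge0}H^0(V,\lfloor-k(K_V+D)\rfloor)$$
is klt [Ko2, Proposition 42]. If $C^\circ\subset C\setminus\{0\}$ is the part over $V^\circ$, then $[C^\circ/\mathbb G_m]$ is the root stack.

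Give $\mathbb A^2$ the weights $(1,1)$. The action on the klt cone $C\times\mathbb A^2$ is free in codimension one, so $((C\times\mathbb A^2)\setminus\{0\})/\mathbb G_m$ is a klt Fano variety. Theorem X gives a free curve in its smooth locus. A general deformation avoids any given subset of codimension two, so we may assume that the curve lies in $(C^\circ\times(\mathbb A^2\setminus\{0\}))/\mathbb G_m$.

This variety is smooth over $[C^\circ/\mathbb G_m]$. The image of the curve there is nonconstant, since the tautological line bundle has nonzero degree on it. Hence the image is free. ∎

**Lemma 2.2.** *Let $(X',F+D')$ be a $\mathbb Q$-factorial plt pair, with $F$ prime and $D'$ standard. There is an orbifold model $\mathcal X$ of $(X',D')$ with the following properties.*

- *The strict transform $\mathcal F$ of $F$ is an orbifold model of $(F,\operatorname{Diff}_FD')$.*
- *$\mathcal F$ and the exceptional divisors have simple normal crossings.*
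- *$\mathcal X$ is quasi-finite over an open subset of $X'$ whose intersection with $F$ is big in $F$.*

*Proof.* Write $D'=\sum_{i=1}^s(1-1/m_i)D_i$, and let $\mathcal X'$ be the stack quotient of
$$\operatorname{Spec}_{X'}\bigoplus_{k\in\mathbb Z^{s+1}}\mathcal O_{X'}\bigl(\lfloor k_0F+\textstyle\sum k_iD_i/m_i\rfloor\bigr)$$
by $\mathbb G_m^{s+1}$. This is a normal Deligne–Mumford stack with coarse space $X'$, equal to the root stack in codimension one.

The preimage $\mathcal F'$ of $F$ is Cartier, and $(\mathcal X',\mathcal F')$ is crepant over $(X',F+D')$. So it is plt and $\mathcal F'$ is normal [KM, 5.20, 5.51]. Both $\mathcal F'$ and $\mathcal X'$ are therefore smooth along a big open subset of $\mathcal F'$.

By adjunction, $K_{\mathcal F'}$ is the pullback of $K_F+\operatorname{Diff}_FD'$. Thus the different is the standard boundary recording the stabilizers of $\mathcal F'$ in codimension one. Now take a functorial log resolution of $(\mathcal X',\mathcal F')$ that is an isomorphism where both are smooth. ∎

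The next lemma replaces Bertini's theorem for formal families.

**Lemma 2.3.** *Let $U$ be a smooth variety over a field $k_0$ of characteristic zero, $A\supset k_0$ a discrete valuation ring, and $\varphi:\operatorname{Spec}A\to U$ a $k_0$-morphism. Suppose that the images of some $k_0$-derivations $\partial_j$ of $A$ generate $\varphi^*T_U$.*

*Then the closed point maps either to the generic point of $U$, or to the generic point of a divisor whose equation pulls back to a uniformizer. The first case occurs if the $\partial_j$ kill a uniformizer.*

*Proof.* Let $u_1,\dots,u_s$ be regular parameters at the image point and $\pi$ a uniformizer of $A$. The matrix $(\partial_j\varphi^*u_i)$ has rank $s$ modulo $\pi$. If $\varphi^*u_i=\pi a_i$, this matrix is $(a_i\partial_j\pi)$ modulo $\pi$. So $s\le1$. If $s=1$, then $a_1$ and some $\partial_j\pi$ are units. ∎

## 3. Multi-arcs

Let $X\subset\mathbb A^n\times\mathbb A^k$ be a normal affine variety of dimension $n$, with coordinates $(x,y)$. Fix equations $h=(h_1,\dots,h_k)$ vanishing on $X$. Fix also a polynomial $g$ divisible by $\det(\partial h/\partial y)$ such that
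$$\emptyset\ne X_g=\{h=0,\ g\ne0\}.$$
Such data exist for any $x:X\to\mathbb A^n$ that is étale at a given point, with $g$ nonzero at that point.

An *arc* of $X$ will mean a map $f:\operatorname{Spec}K[[z]]\to X$ with $g(f)\ne0$. Its *centre* is the image of the closed point.

A *multi-arc of degree $e$* over a ring $A$ is a pair $(Q,f)$ of the following kind. The polynomial $Q\in A[z]$ is monic of degree $e$, $f$ is a point of $X$ over the $Q$-adic completion of $A[z]$, and $g(f)$ is $Q$ times a unit. Let $\mathcal D_e$ be the resulting functor.

Over $K$, a multi-arc consists of one arc at each root of $Q$. We call these arcs its *germs*. We identify an arc $f$ with the multi-arc $(z^e,f)$, where $e=\operatorname{ord}g(f)$.

The next lemma is Drinfeld's construction [Dr].

**Lemma 3.1.** *For $r\ge2$, the truncations $(Q,\ x\bmod Q^{r+1},\ y\bmod Q^r)$ of multi-arcs form a scheme $J_{e,r}$ of finite type. The remaining $Q$-adic coefficients of $x$ give an isomorphism $\mathcal D_e\cong J_{e,r}\times\mathbb A^\infty$.*

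*Proof.* Represent truncations by polynomials $\bar x,\bar y$ of degrees less than $(r+1)e$ and $re$. A bar on a function denotes its value at $(\bar x,\bar y)$. Choose a polynomial matrix $M$ with $Mh_y=h_yM=g\cdot\mathrm{Id}$. Define $J_{e,r}$ by the conditions
$$\bar g=Qu\ \text{ with $u$ invertible modulo }Q,\qquad \bar M\bar h\equiv0\pmod{Q^{r+1}}.$$
For $x=\bar x+Q^{r+1}\xi$ and $y=\bar y+Q^r\zeta$, Taylor expansion gives
$$\bar Mh(x,y)=\bar M\bar h+Q^{r+1}\bigl(u\zeta+\bar M\bar h_x\xi+Q\cdot(\text{a polynomial in }\xi,\zeta)\bigr).$$
So the conditions are necessary. When they hold, each $\xi$ determines a unique $\zeta$ making this expression zero. Since $Q$ is a nonzerodivisor in the completion, this is equivalent to $h(x,y)=0$. Finally, a power of $g$ multiplies $I_X$ into $(h)$, so the solution lies on $X$. ∎

In particular $J_{e,r+1}\cong J_{e,r}\times\mathbb A^{ne}$. A *cylinder* $C\subset\mathcal D_e$ is the preimage of a constructible set $C_r\subset J_{e,r}$. Its closure is again a cylinder. The number
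$$\operatorname{vdim}C=\dim C_r-ne(r+1)$$
is independent of $r$.

Fix a big smooth open set $X^\circ\subset X$ on which $\{g=0\}_{\rm red}$ is smooth. An arc is *good* if it is centred in $X^\circ$ and transverse to this divisor.

Fix also a class $\mathcal P$ of arcs centred in $\{g=0\}$. We require that it is a cylinder in each degree and is invariant under rescaling $z$. Define two closed cylinders in $\mathcal D_e$:

- $\mathcal S_e$ is the closure of the set of multi-arcs whose germs are all good.
- $\mathcal M_e$ is the closure of the set of multi-arcs that have a germ in $\mathcal P$ at $z=0$ and whose other germs are good.

An arc is *smoothable* if it lies in $\mathcal S_e$ or is centred in $X_g$. We write $\overline{\mathcal P}$ for the class of arcs lying in some $\mathcal M_e$. For fixed $e$, membership in $\overline{\mathcal P}$ depends only on a finite jet, and it is invariant under rescaling $z$.

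Now let $\varphi:\operatorname{Spec}K[[z,t]]\to X$ satisfy $g(\varphi(z,0))\ne0$. By Weierstrass preparation, $\varphi$ gives a multi-arc over $K[[t]]$. Its special fibre is the arc $\varphi(z,0)$. Its germs over $\overline{K((t))}$ are the *generic germs* of $\varphi$.

**Lemma 3.2.**

1. *A multi-arc lies in $\mathcal S_e$ if and only if its germs are smoothable. It lies in $\mathcal M_e$ if and only if it has a germ in $\overline{\mathcal P}$ at $0$ and its other germs are smoothable.*
2. *If the generic germs of $\varphi$ are smoothable, so is $\varphi(z,0)$. If the generic germ at $0$ lies in $\overline{\mathcal P}$ and the others are smoothable, then $\varphi(z,0)\in\overline{\mathcal P}$.*

*Proof.* Multiplication $(Q_1,Q_2)\mapsto Q_1Q_2$ is étale on coprime pairs. By the Chinese remainder theorem, the pullback of $J_{e_1+e_2,r}$ along it is the coprime locus of $J_{e_1,r}\times J_{e_2,r}$. The sets defining $\mathcal S_e$ and $\mathcal M_e$ pull back to products, where for $\mathcal M_e$ we restrict to $Q_2(0)\ne0$. Closure commutes with étale pullback and with products. This proves (1). Part (2) follows because $\mathcal S_e$ and $\mathcal M_e$ are closed. ∎

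**Lemma 3.3.** *Let $\mathcal Y\to X$ be a birational morphism from an orbifold. Suppose that, for each prime divisor of $\mathcal Y$ in $\{g=0\}$, every arc centred at its generic point and transverse to it is smoothable. Then every arc of $X$ that lifts to a map $\operatorname{Spec}K[[z]]\to\mathcal Y$ is smoothable.*

*Proof.* Write the lift in étale coordinates as $\alpha(z)\in K[[z]]^n$. Adjoin indeterminates $\kappa=(\kappa_1,\dots,\kappa_n)$ to $K$, pass to the algebraic closure, and put $\varphi=\alpha(z)+t\kappa$. The derivations $\partial/\partial\kappa_j$ generate $\varphi^*T_{\mathcal Y}$ where $t\ne0$.

Apply Lemma 2.3 at each prime factor of $g(\varphi)$. The Weierstrass polynomial of such a factor is separable. So each generic germ is transverse to a divisor at its generic point. Conclude by Lemma 3.2(2). ∎

**Lemma 3.4.** *Let $Y\to X$ be a resolution that is an isomorphism over $X_g$, such that the preimage of $\{g=0\}$ is an snc divisor $\sum G_i$. Put $j_i=\operatorname{ord}_{G_i}(dx_1\wedge\dots\wedge dx_n)$.*

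1. *Fix contact orders $v_i\geq0$ along the $G_i$, not all zero, and an irreducible open subset of the corresponding locally closed stratum. The arcs with these contact orders and centre in this subset form an irreducible cylinder with*
$$\operatorname{vdim}=-\sum v_i(1+j_i).$$
2. *Let $\Lambda$ be an $\mathbb R$-Cartier divisor on $X$ supported in $\{g=0\}$. The sum $\Lambda\cdot f$ of its orders along the germs of $f$ is constant on each irreducible closed cylinder.*

*Proof.* (1) In the arc space of $Y$, these arcs form an irreducible cylinder of codimension $\sum v_i$. They also form a cylinder in $\mathcal D_e$, because $Y\to X$ is an isomorphism over $X_g$. Since $X_g\to\mathbb A^n$ is étale, Lemma 3.1 shows that a truncation is determined up to finitely many choices by $Q$ and its $x$-part. So we must compute the codimension of the image under $\sigma:Y\to\mathbb A^n$.

This is the change of variables argument of [DL]. The Jacobian of $\sigma$ has order $j=\sum v_ij_i$ along each of our arcs $\gamma$. For $m\gg0$, Hensel's lemma shows that $\sigma$ maps the arcs congruent to $\gamma$ modulo $z^m$ bijectively onto
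$$\sigma(\gamma)+z^m\,d\sigma(\gamma)K[[z]]^n.$$
This is a coset of a submodule of colength $nm+j$. As $\sigma$ is finite-to-one on our arcs, it raises the codimension by $j$.

(2) It suffices to compare the two fibres of a family $\varphi$ as above. The divisor $\varphi^*\Lambda$ is a combination of prime factors of the Weierstrass polynomial of $g(\varphi)$. Each factor has the same degree on both fibres. ∎

## 4. Smoothing arcs through klt singularities

Keep the notation of Section 3.

**Theorem 4.1.** *Let $(X,\Delta_0)$ be klt with rational coefficients. Let $Y\to X$ be a log resolution of it that is an isomorphism over $X_g$, with exceptional divisors $F_i$. There is a root stack $\mathcal Y\to Y$ along the $F_i$ such that every arc of $X$ that lifts to a map $\operatorname{Spec}K[[z]]\to\mathcal Y$ is smoothable.*

*Proof.* Let $\Gamma$ be the strict transform of $\Delta_0$ plus $\sum F_i$. A $(K_Y+\Gamma)$-MMP over $X$ with scaling contracts every $F_i$ [Bi, Theorem 1.8]. Number the $F_i$ in reverse order of contraction. We choose positive integers $m_1,m_2,\dots$ successively so that:

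$(\dagger_i)$ every arc centred at the generic point of $F_i$ with contact order $m_i$ is smoothable.

Lemma 3.3 then proves the theorem for the root stack of orders $m_i$.

*Choice of $m_i$.* Let $X'\to X''$ be the step that contracts $F=F_i$, and let $\Gamma'$ be the boundary on $X'$. The exceptional divisors of $X'\to X$ are $F_1,\dots,F_i$. Put $D'=\sum_{j<i}(1-1/m_j)F_j$. The pair $(X',F+D')$ is plt. Take $\mathcal X\supset\mathcal F$ from Lemma 2.2, and let $\mathcal X^\circ$ be the part over the open set given there.

The effective divisor $\Gamma'-F-D'$ does not contain $F$, so it is nonnegative on the contracted ray. Hence a general fibre of $(F,\operatorname{Diff}_FD')$ over its image in $X''$ satisfies the hypotheses of Lemma 2.1. We obtain a free rational curve $R$ in the corresponding fibre of $\mathcal F\cap\mathcal X^\circ$. It is also free in $\mathcal F$, because a general fibre has trivial normal bundle. Put
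$$m_i=-\mathcal F\cdot R>0.$$

*Proof of $(\dagger_i)$.* Let $\alpha$ be a $K$-arc as in $(\dagger_i)$. Replace $R$ by a free deformation over $K$ through the centre of $\alpha$. Let $\Sigma$ be the blow-up of $\operatorname{Spec}K[[z,t]]$ at the closed point. Let $C$ be the exceptional curve and $L$ the strict transform of $\{t=0\}$. Then $R$ and $\alpha$ glue to a map $C\cup L\to\mathcal X^\circ$.

The divisor $\mathcal F$ defines a smooth morphism $\mathcal X^\circ\to[\mathbb A^1/\mathbb G_m]$ with relative tangent bundle $T_{\mathcal X}(-\log\mathcal F)$. The divisor $m_iC$ defines a morphism $\Sigma\to[\mathbb A^1/\mathbb G_m]$. These are compatible on $C\cup L$. Indeed, both give $(\mathcal O,z^{m_i})$ on $L$ and $(\mathcal O(-m_i),0)$ on $C$, and the identification on $C$ can be scaled to match at the node.

The obstruction to extending the lift from $jC+L$ to $(j+1)C+L$, for $j\ge1$, lies in
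$$H^1\bigl(\mathbb P^1,R^*T_{\mathcal X}(-\log\mathcal F)\otimes\mathcal O(j-1)\bigr).$$
This group vanishes, since $R^*T_{\mathcal X}(-\log\mathcal F)$ is an extension of $R^*T_{\mathcal F}$ by $\mathcal O$. By Grothendieck existence and Tannaka duality [HR], we obtain a morphism $\Sigma\to\mathcal X^\circ$. It restricts to $\alpha$ on $L$ and pulls $\mathcal F$ back to $m_iC$.

Since $X$ is affine, this morphism induces $\varphi:\operatorname{Spec}K[[z,t]]\to X$ with special arc $\alpha$. The generic germs of $\varphi$ lift to $\mathcal X^\circ\setminus\mathcal F$. They are smoothable by Lemma 3.3 and $(\dagger_1),\dots,(\dagger_{i-1})$. So $\alpha$ is smoothable by Lemma 3.2(2). ∎

## 5. Sectors and links

Let $\mathcal Y$ be a separated Deligne–Mumford stack. A *sector* is an isomorphism class of pairs $(y,\gamma)$ with $y\in\mathcal Y(\mathbb C)$ and $\gamma\in\operatorname{Aut}(y)$. A *twisted arc* is a morphism
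$$\alpha:[\operatorname{Spec}\mathbb C[[w]]/\mu_N]\to\mathcal Y,\qquad z=w^N.$$
We freely replace $N$ by a multiple. The sector $s(\alpha)$ is the closed point together with the image of $e^{2\pi i/N}$. We use three elementary facts.

- If $\mathcal Y$ is smooth and connected, every sector is that of a *general* twisted arc, meaning one whose generic point lies in a prescribed dense open set. To see this, linearize $\gamma$ in an étale chart.
- A twisted arc is determined by its generic point. If $\mathcal Y$ is proper over a variety $T$, a $\mathbb C((z))$-point whose image in $T$ extends over $\mathbb C[[z]]$ extends to a twisted arc, by (O2).
- Let $\sigma:\mathcal X\dashrightarrow\mathcal Y$ be a rational map of orbifolds proper over $T$, defined at the generic point of $\alpha$. Then $s(\sigma\alpha)$ is unchanged if $\alpha$ is replaced by a twisted arc, over any $K$, congruent to it modulo a high power of $z$. This is Hensel's lemma on étale charts of the graph of $\sigma$.

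**Definition.** A *link* from a sector $s$ to a sector $s'$ is a morphism
$$\varphi:[(\operatorname{Spec}\mathbb C[[w,t]]\setminus\{0\})/\mu_N]\to\mathcal Y,$$
where $\mu_N$ acts on $w$, with two properties.

- Over $\overline{\mathbb C((t))}$, the point $w=0$ with its automorphism is isomorphic to $s$.
- The restriction to $t=0$ extends to a twisted arc, the *final arc*, with sector $s'$.

We write $s\rightsquigarrow s'$ if there is a finite, possibly empty, chain of links from $s$ to $s'$.

Morphisms take links to links. If $\mathcal Y$ maps to an affine variety, linked sectors have the same image there.

Links and twisted arcs also lift to the gerbe of $m$-th roots of a line bundle, with any prescribed lift of the initial sector. Indeed, the pulled-back line bundle is given by a character of $\mu_N$. After replacing $N$ by $mN$, the $m$-th roots of this character give all the required lifts.

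**Lemma 5.1.** *Let $\alpha$ be a twisted arc of an orbifold $\mathcal Y$, let $\Xi\subset\mathcal Y$ be closed of codimension at least two, and let $\ell\ge1$. Suppose we are given either*

*(i) a link from $s(\alpha)$ to $s'$ and a dense open set $\mathcal Y^\circ\subset\mathcal Y$, or*

*(ii) a twisted arc $\beta$ with $s(\beta)=s(\alpha)$.*

*Then, for $N$ sufficiently divisible, there is a link $\psi$ with the following properties.*

1. *Along $w=0$, over $\overline{\mathbb C((t))}$, it is congruent modulo $z^\ell$ to $\alpha(t^aw)$ for some $a$.*
2. *It maps $\{wt\ne0\}$ into $\mathcal Y\setminus\Xi$.*
3. *In case (i), its final arc has sector $s'$ and generic point in $\mathcal Y^\circ$. In case (ii), its final arc is $\beta(w^q)$ for some $q\equiv1\pmod N$.*

*Proof.* Let $\varphi$ be the given link in case (i), and let $\varphi(w,t)=\beta(w)$ in case (ii). Write $\mathcal Y=[U/\mathrm{GL}_r]$, and embed $U$ equivariantly as an open subset of an affine variety $\bar U$.

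An equivariant vector bundle on the punctured spectrum extends to a free module, so it comes from a representation $\gamma:\mu_N\to\mathrm{GL}_r$. Thus $\varphi$ is a $\gamma$-equivariant map $\operatorname{Spec}\mathbb C[[w,t]]\to\bar U$ sending the punctured spectrum into $U$. Likewise $\alpha$ is an equivariant map to $U$, and we may use the same $\gamma$.

After extracting a root of $t$, we have $\varphi(0,t)=\tau\cdot\alpha(0)$ for some $\tau\in\mathrm{GL}_r(\mathbb C((t)))$ centralizing $\gamma$. Replace $\varphi(w,t)$ by $\varphi(w^q,t)$, with $q\equiv1\pmod N$ large. Then $\varphi\equiv\tau\cdot\alpha(0)\pmod{z^\ell}$.

*Flows.* Let $\theta$ be a vector field on $\bar U$ with coefficients in the ideal $(w,t)$. Define $\exp(\theta)\varphi$ by
$$f\mapsto\sum_i(\theta^if)(\varphi)/i!.$$
This map is equivariant if $\theta$ is invariant. If the coefficients lie in a high power of $(w,t)$, it still sends the punctured spectrum into $U$. This follows from Nakayama's lemma, since the pullback by $\varphi$ of the ideal of $\bar U\setminus U$ contains a power of $(w,t)$. Fix $\gamma$-eigenvectors $\theta_j$ that generate the module of vector fields on $\bar U$.

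*Prescribing the jet.* Solving order by order, choose $p_j\in w\mathbb C[w]$ such that $\sum p_j\theta_j$ is invariant and
$$\exp\Bigl(\sum p_j\theta_j\Bigr)\alpha(0)\equiv\alpha\pmod{z^\ell}.$$
For $a\gg0$, the field $\theta=\sum p_j(t^aw)\,\tau_*\theta_j$ is divisible by a high power of $t$. So $\varphi_1=\exp(\theta)\varphi$ satisfies (1) and has the same final arc as $\varphi$.

*Making the link general.* Let $k_0\subset\mathbb C$ be a countable algebraically closed field over which all the data so far are defined. Choose $\kappa_j\in\mathbb C$ algebraically independent over $k_0$. Put $\epsilon=1$ in case (i) and $\epsilon=t$ in case (ii), and set
$$\psi=\exp\Bigl(\sum_j\kappa_j\,\epsilon\,w^{M_j}\theta_j\Bigr)\varphi_1.$$
Here the $M_j$ are large and chosen to make each term invariant. This preserves (1) and the final sector. In case (ii) it also preserves the final arc.

Extend $\partial/\partial\kappa_j$ to $\mathbb C$ and apply it to coefficients. By the formula for the derivative of the exponential,
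$$\frac{\partial\psi}{\partial\kappa_j}=\epsilon\,w^{M_j}\Bigl(\theta_j(\psi)+\sum_k b_{jk}\theta_k(\psi)\Bigr),\qquad b_{jk}\in(w,t).$$
These vectors generate $\psi^*T_U$ where $\epsilon w\ne0$. Lemma 2.3 gives (2). In case (i), applied at the prime $(t)$, it also gives (3). ∎

**Lemma 5.2.** *Let $\sigma:\mathcal X\dashrightarrow\mathcal Y$ be a rational map of orbifolds proper over an affine variety $T$, defined outside a closed set $\Xi$ of codimension at least two. Let $\alpha,\beta$ be twisted arcs of $\mathcal X$ with generic points outside $\Xi$. If $s(\alpha)\rightsquigarrow s(\beta)$, then $s(\sigma\alpha)\rightsquigarrow s(\sigma\beta)$.*

*Proof.* Apply Lemma 5.1(i) to each link of the chain in turn. Take $\mathcal Y^\circ$ there to be $\mathcal X\setminus\Xi$, take $\ell$ large, and start each time from the preceding final arc. Finish with Lemma 5.1(ii).

Each resulting link $\psi$ maps $\{w\ne0\}$ into the domain of $\sigma$. By (O2), $\sigma\psi$ extends over $w=0$ after increasing $N$. By property (1), its sector there is that of the image of the starting arc. So the maps $\sigma\psi$ form a chain of links. The chain ends at $s(\sigma\beta)$, because $q\equiv1\pmod N$. ∎

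**Lemma 5.3.** *Let $\mathcal Y\to X$ be as in Theorem 4.1. Let $\alpha,\beta$ be twisted arcs on which $g$ is nonzero, with $s(\alpha)\rightsquigarrow s(\beta)$. If the image of $\alpha$ in $X$ lies in $\overline{\mathcal P}$, then so does the image of $\beta(w^q)$ for some $q\ge1$.*

*Proof.* Construct successive links in the same way, now with $\mathcal Y^\circ=X_g$. Each induces a map $\operatorname{Spec}\mathbb C[[z,t]]\to X$. Its generic germ at $0$ agrees to high order with a rescaling of the starting arc, so it lies in $\overline{\mathcal P}$. Its other generic germs lift to untwisted arcs of $\mathcal Y$, so they are smoothable. By Lemma 3.2(2), each final arc lies in $\overline{\mathcal P}$. ∎

## 6. Moving sectors into the non-klt locus

For a birational model $\mathcal Y$ of a pair $(V,\Delta)$, let $\operatorname{Nklt}(\mathcal Y)$ be the union of the centres on $\mathcal Y$ of the divisors with log discrepancy $\le0$.

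**Theorem 6.1.** *Let $(V,\Delta)$ be a pair with rational coefficients. Let $\pi:V\to T$ be a projective morphism to an affine variety, with $\pi_*\mathcal O_V=\mathcal O_T$ and $-(K_V+\Delta)$ ample. Let $D\le\Delta$ be a standard boundary and $\mathcal Y$ an orbifold model of $(V,D)$.*

*Suppose that $\operatorname{Nklt}(\mathcal Y)$ meets the fibre over a closed point $o\in T$. Then for every sector $s$ over $o$ there is a sector $s'$ on $\operatorname{Nklt}(\mathcal Y)$ with $s\rightsquigarrow s'$.*

All the links come from the following bend-and-break argument.

**Lemma 6.2.** *Let $(V,\Delta)$ be a projective $\mathbb Q$-factorial dlt pair of Picard number one, with $-(K_V+\Delta)$ ample. Let $S$ be a component of $\lfloor\Delta\rfloor$, let $D\le\Delta$ be standard, and let $\mathcal Y$ be an orbifold model of $(V,D)$. Then every sector $s$ links to a sector over $S$.*

*Proof.* Let $\mathcal H$ be the reduced preimage of $S$ in $\mathcal Y$. Lemma 2.1 gives a free rational curve $R$ in $\mathcal Y$ that avoids the exceptional locus. If $m$ is the stabilizer order along $S$, then $D+S/m\le\Delta$. Therefore
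$$-(K_{\mathcal Y}+\mathcal H)\cdot R=-(K_V+D+S/m)\cdot R>0.\tag{2}$$

Compactify a general algebraic twisted arc with sector $s$, using (O2). This gives a proper orbifold curve $\mathcal C$ with a point $p$ and a map $f_0:\mathcal C\to\mathcal Y$ with sector $s$ at $p$. Put $b=h^1(f_0^*T_{\mathcal Y}(-p))$.

Attach $k$ free deformations of $R$ at general points $p_i$ of $\mathcal C$. We smooth most of these teeth as in [Ko1, II.7.9]. Blow up $\mathcal C\times\mathbb A^k$ along the loci $\{p_i\}\times\{t_i=0\}$, and consider maps from the fibres to $\mathcal Y$ that are fixed on the residual gerbe at $p$.

At our comb, the space of such maps has dimension at least $k+h^0-h^1$, and its fibre over $0$ has dimension at most $h^0$. Here $h^i$ refers to $T_{\mathcal Y}(-p)$ on the comb, and $h^1=b$ because the teeth are free. So the image in $\mathbb A^k$ has dimension at least $k-b$. Discarding the unsmoothed teeth gives a map $f:\mathcal C\to\mathcal Y$ with sector $s$ at $p$. Its class is $f_0+k'R$ with $k'\ge k-b$.

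The deformations of $f$ fixed at $p$ have dimension at least $-k'K_{\mathcal Y}\cdot R+O(1)$. The set $f^{-1}(\mathcal H)$ has at most $k'\mathcal H\cdot R+O(1)$ points. By (2), for large $k$ there is a nonconstant family of such maps, over a smooth curve $B$, for which this finite set is constant. Let $C^\circ$ be its complement in the coarse curve, and let $\bar B$ be the smooth completion of $B$.

For some $b_0\in\bar B$, the rational map $C^\circ\times\bar B\dashrightarrow V$ sends the generic point of $C^\circ\times\{b_0\}$ into $S$. Otherwise every regular function on the affine variety $V\setminus S$ would pull back to a regular function on $C^\circ\times\bar B$. The family would then be constant.

Let $t$ be a local parameter at $b_0$. After extracting a root of $t$, the family of maps to $\mathcal Y$ extends over the generic point of $\mathcal C\times\{b_0\}$, by (O2). Its restriction to the punctured formal neighbourhood of $(p,b_0)$ is the required link. ∎

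*Proof of Theorem 6.1.* We use induction on $\dim V$. Sectors lift to higher orbifold models, by lifting general twisted arcs. So we may assume that $\mathcal Y$ is the root stack of a standard boundary $D_Y$ on a high log resolution $Y$. If $\dim T>0$, we also assume that $\mathfrak m_o\mathcal O_Y=\mathcal O_Y(-\Phi)$ for a divisor $\Phi$.

Let $\Delta_Y$ be the crepant pullback of $\Delta$. By Kodaira's lemma we may choose $\Theta_0\ge\Delta_Y$ such that $-(K_Y+\Theta_0)$ is ample and $\Theta_0$ has the same components of coefficient $\ge1$ as $\Delta_Y$. We may assume that all these divisors lie in one snc divisor.

**An auxiliary MMP.** Suppose that $\Theta\ge\Theta_0$ is supported on this snc divisor and that $-(K_Y+\Theta)$ is ample. Define a boundary $\Gamma$ by giving coefficient one to the components of $\Theta^{\ge1}$ and taking $\max(\Theta,D_Y)$ elsewhere.

Let $S\le\lfloor\Gamma\rfloor$ be a reduced divisor containing $\operatorname{Nklt}(Y)$ and every component of $\Theta^{>1}$. For small $\varepsilon>0$, choose a general ample $A\sim_{\mathbb Q}-(K_Y+\Theta)-\varepsilon S$. Then $(Y,\Gamma+A)$ is dlt and
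$$K_Y+\Gamma+A\sim_{\mathbb Q}P-S^+.\tag{3}$$
Here $S^+\ge0$ has support $S$, and $P$ is the positive part of $D_Y-\Theta$. The divisor $P$ has no component in $\lfloor\Gamma\rfloor$. It is exceptional over $V$, because $D\le\Delta$.

Suppose that $0\le\Psi\sim_{\mathbb Q}P-S^+$. Since $H^0(Y,kP)=H^0(T,\mathcal O_T)$ for divisible $k$, we have
$$k(\Psi+S^+)=kP+\operatorname{div}(u)\quad\text{for some }0\ne u\in\mathfrak m_o.\tag{4}$$
The function $u$ vanishes at $o$ because $S$ meets the fibre and shares no component with $P$.

Run a $(K_Y+\Gamma+A)$-MMP over $T$ with scaling. It ends with a good minimal model or a Mori fibre space [BCHM]. Primes will denote pushforwards to a model occurring in this MMP. The map from $Y$ to such a model is an isomorphism at the generic point of every lc centre of that model.

**Case 1: $\dim T>0$.** For each component $F_i$ of $\Phi$ outside $\operatorname{Nklt}(Y)$, let $\lambda_i>0$ be the number for which $F_i$ has coefficient one in $\Theta_0+\lambda_i\Phi$. Perturb $\Theta_0$ so that the $\lambda_i$ are distinct. Fix $F=F_i$ and put
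$$\Theta=\Theta_0+\lambda_i\Phi,\qquad S=\operatorname{Nklt}(Y)+\sum_{\lambda_j<\lambda_i}F_j.$$
Since $-\Phi$ is nef, the auxiliary MMP applies, with $\lfloor\Gamma\rfloor=S+F$. Links stay over $o$. By induction on $\lambda_i$, it therefore suffices to move every sector on $F$ to a sector on $S$.

The MMP cannot end with a minimal model on which $F$ survives. If it did, semiampleness would give a divisor $\Psi$ not containing $F$, contrary to (4). So there is a model $X'$, on which $F$ survives as $F'$, with an extremal contraction that either contracts $F'$ or is a Mori fibration.

In both cases $F'$ is a union of positive-dimensional fibres. In the fibration case this holds because $F'$ does not dominate $T$, so it is trivial on the extremal ray. Hence $P'$ is nonnegative on the ray. By (3), $S'$ meets every fibre contained in $F'$.

Let $F'\to T_F$ be the Stein factorization of the contraction, and write
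$$K_{F'}+\Delta_F=(K_{X'}+\Gamma'+A')|_{F'}.$$
The pair $(F',\Delta_F)$ is dlt, and $-(K_{F'}+\Delta_F)$ is ample over $T_F$. Its non-klt locus $S'\cap F'$ meets every fibre. Every lc place of this pair has centre in $S\cap F$ on the original divisor $F\subset Y$.

Let $D'$ be the pushforward of $D_Y$ with its $F$-term removed. Apply Lemma 2.2 to $(X',F'+D')$ to obtain $\mathcal X\supset\mathcal F$. Note that $\operatorname{Diff}_{F'}D'\le\Delta_F$.

Form a root stack $\widetilde{\mathcal X}\to\mathcal X$ as follows. Along $\mathcal F$ use the order that $F$ has in $\mathcal Y$. Along the exceptional divisors of $\mathcal X\to X'$ use sufficiently divisible orders. Then $\sigma:\widetilde{\mathcal X}\dashrightarrow\mathcal Y$ is defined in codimension one, and it is an isomorphism at the generic point of $F$. The divisor $\widetilde{\mathcal F}$ over $\mathcal F$ is a gerbe of roots of a line bundle.

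Let $s$ be a sector of $\mathcal Y$ on $F$. Choose a general twisted arc with sector $s$ inside the divisor of $\mathcal Y$ over $F$. It has the form $\sigma\alpha$ for a twisted arc $\alpha$ of $\widetilde{\mathcal F}$.

Apply the induction hypothesis locally over $T_F$, on an orbifold model of $(F',\operatorname{Diff}_{F'}D')$ that dominates both $\mathcal F$ and $F$. We get a chain of links in $\mathcal F$. It starts at the sector of the image of $\alpha$, and it ends at the sector of a general twisted arc whose centre on $F$ lies in $S$.

Lift the chain and this last arc to $\widetilde{\mathcal F}$, and call the lifted arc $\beta$. Then $s(\alpha)\rightsquigarrow s(\beta)$. Lemma 5.2 gives $s\rightsquigarrow s(\sigma\beta)$, and the latter sector lies on $S$.

**Case 2: $T$ is a point.** Take $\Theta=\Theta_0$ and $S=\operatorname{Nklt}(Y)$. By (4), no divisor $\Psi$ exists. So the MMP ends with a Mori fibre space $V'\to T'$, and $S'$ meets every fibre by (3).

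Choose an orbifold model of $(V',D_Y')$ that maps to $\mathcal Y$. Its non-klt locus for $(V',\Gamma'+A')$ maps into $S$. It therefore suffices to prove the theorem for this pair, locally over $T'$.

If $\dim T'>0$, Case 1 applies. Otherwise Lemma 6.2 moves any sector to one over a point of $S'$. Now apply Case 1 to the identity map of an affine neighbourhood of that point. ∎

## 7. Proofs of the main results

### Proof of Theorem B

**Set-up.** Shrink $X$ to an affine neighbourhood of the generic point of $Z'$. We may assume that $Z\cap W=Z'$, that $\Delta'$ from $(*)$ is defined on $X$, and that $m(K_X+\Delta')\sim0$ for some $m\ge2$.

Since $X$ is smooth at the generic point of $W$, there is a linear system containing $m\Delta'$ that is free at that point. Let $\Delta_0$ be $1/m$ times a general member. Any non-klt place of $(X,\Delta_0)$ would be an lc place of $(X,\Delta')$, and so would have centre $W$. But $W\not\subset\operatorname{Supp}\Delta_0$. Hence $(X,\Delta_0)$ is klt.

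Put $n=\dim X$ and $d=\dim W$. Choose $x:X\to\mathbb A^n$, étale at the generic point of $W$, such that $x_{d+1},\dots,x_n$ define the branches of $\Delta$ there. Choose $h$ and $g$ as in Section 3, with $g|_W\ne0$. After multiplying $g$ by a suitable function, we may assume that $X_g$ misses $Z\cup\operatorname{Supp}\Delta_0$, and that on $X_g$
$$\Delta=\operatorname{div}(x_{d+1}\cdots x_n),\qquad W=\{x_{d+1}=\dots=x_n=0\}.$$
Setting $x_{d+1}=\dots=x_n=0$ in $h$ and $g$ gives data as in Section 3 for $W$. The schemes $J_{e,r}(W)$ are cut out in $J_{e,r}(X)$ by the same equations.

Take a log resolution $Y\to X$ of $\Delta+\operatorname{div}(g)$ that is an isomorphism over $X_g$. We require that $E$ appears on $Y$ and that the preimage of $Z$ is a divisor. Let $G_i$ be the components over $\{g=0\}$. Let $W_Y$ be the strict transform of $W$, and let $G'_j$ be the components of the divisors $G_i\cap W_Y$.

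Choose $X^\circ$ so that $Y\to X$ is an isomorphism over it. Let $\mathcal P$ consist of the arcs with contact order one along $E$ and zero along the other $G_i$. Every arc in $\overline{\mathcal P}$ is centred in $Z$.

Let $\mathcal Y$ be the root stack of Theorem 4.1. It is an orbifold model of $(X,0)$. Its non-klt locus for $(X,\Delta')$ is the smooth substack over $W_Y$.

**Step 1. For every closed point $o\in Z'$, the class $\overline{\mathcal P}$ contains an arc of $W$ centred at $o$.**

Choose a point of $E$ over $o$. Take local coordinates there in which $E=\{y_1=0\}$ and each $G_i$ through the point is a coordinate hyperplane. For $b$ sufficiently divisible, consider
$$\varphi(z,t)=\bigl(z,(z+t)^b,\dots,(z+t)^b\bigr).$$
Its generic germ at $0$ lies in $\mathcal P$. Its only other possible generic germ is at $z=-t$, and that germ lifts to $\mathcal Y$. So $\alpha=\varphi(z,0)$ lies in $\overline{\mathcal P}$.

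Regard $\alpha$ as a twisted arc of $\mathcal Y$. Theorem 6.1, applied to $(X,\Delta')$ over $T=X$, moves $s(\alpha)$ to a sector on $W_Y$ over $o$. Choose a general twisted arc $\beta$ with that sector inside the substack over $W_Y$. Lemma 5.3 now proves Step 1.

**Step 2. A lower bound on dimension.**

Let $Z^\circ\subset Z'$ be the dense open set obtained by removing the images of those $G'_j$ whose images do not contain $Z'$. Among the $\mathbb C$-arcs of $W$ that lie in $\overline{\mathcal P}$ and are centred in $Z^\circ$, choose $f$ with $e=\operatorname{ord}g(f)$ minimal.

Let $M$ be an irreducible component of $\mathcal M_e$ containing $f$. A general member of $M$ has a germ transverse to $G_{i_0}=E$ at $z_0=0$. Its other germs lie at moving points $z_1,\dots,z_k$ and are transverse to non-exceptional divisors $G_{i_1},\dots,G_{i_k}$. By Lemma 3.4(1) and the product decomposition in the proof of Lemma 3.2,
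$$\operatorname{vdim}M=k-\sum_{l=0}^k(1+j_{i_l}).$$

Work at a level $r\gg0$. The $z_l$ are roots of the monic polynomial $Q$. So they are regular functions on some irreducible finite cover $\widetilde M_r$ of $M_r$. For $d<b\le n$, the truncation $\bar x_b$ is divisible on $\widetilde M_r$ by
$$P_b=\prod_{l=0}^k(z-z_l)^{\operatorname{ord}_{G_{i_l}}(x_b)},$$
because it is so at a general point. The condition $\bar x_b=0$ is therefore given by $e(r+1)-\deg P_b$ equations.

Take a component of their common zero locus through a point over $f$. Its image defines an irreducible closed cylinder $C\subset\mathcal D_e(W)$ with $f\in C\subset M$. Computing virtual dimension in $\mathcal D_e(W)$, Krull's theorem gives
$$\operatorname{vdim}C\ge\operatorname{vdim}M+\sum_{b>d}\deg P_b=k-\sum_{l=0}^k\bigl(1+\operatorname{ord}_{G_{i_l}}\Omega\bigr),$$
where
$$\Omega=\frac{dx_1\wedge\dots\wedge dx_n}{x_{d+1}\cdots x_n}.$$

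The divisor $\Lambda=\operatorname{div}_X(\Omega)+\Delta$ is $\mathbb R$-Cartier and supported in $\{g=0\}$. For each $i$,
$$1+\operatorname{ord}_{G_i}\Omega=a(G_i;X,\Delta)+\operatorname{ord}_{G_i}\Lambda.$$
For $l\ge1$ we have $a(G_{i_l};X,\Delta)\le1$, since $G_{i_l}$ is a divisor on $X$ and $\Delta\ge0$. By Lemma 3.4(2), $\sum_l\operatorname{ord}_{G_{i_l}}\Lambda=\Lambda\cdot f$. Hence
$$\operatorname{vdim}C\ge-a(E;X,\Delta)-\Lambda\cdot f.\tag{5}$$

**Step 3. An upper bound on dimension.**

Consider a general member of $C$. By Lemma 3.2(1), its germ at $0$ is an arc of $W$ in $\overline{\mathcal P}$. This germ is centred in $Z^\circ$, since $Z^\circ$ is open in $Z\cap W$ and $f\in C$. Minimality of $e$ forces $Q=z^e$. So $C$ consists of single arcs.

Let $v_j$ be the contact orders of a general member with the $G'_j$. The residue of $\Omega$ along $W$ is $\pm dx_1\wedge\dots\wedge dx_d$. By the definition of the different,
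$$1+\operatorname{ord}_{G'_j}(dx_1\wedge\dots\wedge dx_d)=a(G'_j;W,\Delta_W)+\operatorname{ord}_{G'_j}(\Lambda|_W).$$
Lemma 3.4, applied to $W$, gives
$$\operatorname{vdim}C\le-\sum_jv_j\,a(G'_j;W,\Delta_W)-\Lambda\cdot f.\tag{6}$$
Comparing (5) and (6), we obtain
$$\sum_jv_j\,a(G'_j;W,\Delta_W)\le a(E;X,\Delta).\tag{7}$$

Every term on the left is nonnegative. Indeed, a component of $G_i\cap W_Y$ has log discrepancy $a(G_i;X,\Delta)\ge0$.

A general arc of $C$ is centred in $Z^\circ$, so its lift to $W_Y$ meets some $G_i$ that maps into $Z$. Let $E'=G'_j$ be the component of $G_i\cap W_Y$ that it meets. Then $v_j\ge1$, so (7) gives
$$a(E';W,\Delta_W)\le a(E;X,\Delta).$$
The image of $E'$ lies in $Z'$ and meets $Z^\circ$. By the definition of $Z^\circ$, it equals $Z'$. This proves the first assertion.

**Step 4. Equality of minimal log discrepancies.**

Taking $Z=\overline{\{\eta\}}$ gives $\operatorname{mld}_\eta(W,\Delta_W)\le\operatorname{mld}_\eta(X,\Delta)$. Conversely, $\operatorname{mld}_\eta(W,\Delta_W)$ is computed by some $G'_j$ with image $Z$. The blow-up of $Y$ along $G'_j$ gives a divisor over $X$ with centre $Z$ and the same log discrepancy. ∎

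### Proof of Theorem A

The divisor $S$ is normal, so it is a stratum of $(X,S+B)$. Approximate $B_0$ by a rational divisor, keeping the pair plt [Ko3, 2.21]. Near $S$, the only lc centre of this pair is $S$. So $(*)$ holds and Theorem B applies. ∎

### Proof of Corollary C

By inversion of adjunction, we may shrink $X$ around $X_0$ so that $(X,X_0+B)$ is plt. Let $E$ compute the minimal log discrepancy of $(X,B)$ at the generic point of $\sigma(T)$. Restricting a log resolution to a general fibre shows that
$$a(E;X,X_0+B)=a(E;X,B)=\operatorname{mld}_{\sigma(t)}(X_t,B_t)$$
for all but finitely many $t$. Apply Theorem B with $W=X_0$ and $Z'=\{\sigma(0)\}$. ∎
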